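# The largest two-distance sets in almost every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g(d)$ be the largest size of a two-distance set in $\mathbb R^d$. We prove that $g(d)=\binom{d+1}2$ for all but $O(D^{9/10})$ dimensions $d\le D$, with a unique extremal configuration. This also solves Erdős's problem on isosceles sets in almost every dimension. We show that $g(d)\le\binom{d+1}2+2$ unless $d$ is within a bounded distance of an odd square. Finally, we prove that Blokhuis's bound $\binom{d+2}2$ is attained only for $d=1$ and $d=8$.

## 1. Introduction

A finite set in $\mathbb R^d$ is a *two-distance set* if exactly two distances occur between its distinct points. For $d\ge3$, the set $\mathcal J_d$ of edge midpoints of a regular $d$-simplex is an example. Together with the bound of Blokhuis [4] and Bannai–Bannai–Stanton [1], this gives
$$\binom{d+1}2\le g(d)\le\binom{d+2}2. \tag{1.1}$$

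**Previous results.** The values of $g(d)$ for $d\le8$ were completed by Lisoněk [11]. Those for $9\le d\le22$ were recently found by Bu, Lee, Sheng, Tsai, Yi and Yu [5]. Ge, Koolen and Munemasa [7] and Yi [14] showed that $277\le g(23)\le299$. For $d\ge24$, (1.1) is to my knowledge the best known estimate. Better bounds are known for certain distance ratios [5, 6]. For sets on a sphere, Glazyrin and Yu [8] proved that the maximum is $\binom{d+1}2$ when $d\ge7$ and $d+3$ is not an odd square.

The upper bound in (1.1) is also the size of a tight Euclidean $4$-design. In his study of this correspondence, Nozaki [12] noted that Lisoněk's 45-point set in $\mathbb R^8$ was the only known nontrivial set attaining the bound. Whether there are others has remained open. A special family was treated in [2], the range $9\le d\le23$ was excluded in [14], and the case $d=24$ was posed as a problem in [7].

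**New results.**

**Theorem 1.** *For all but $O(D^{9/10})$ integers $d\le D$, we have $g(d)=\binom{d+1}2$, and every two-distance set of this size in $\mathbb R^d$ is similar to $\mathcal J_d$.*

**Theorem 2.** *There is an absolute constant $C$ such that $g(d)\le\binom{d+1}2+2$ whenever $d$ differs from every odd square by more than $C$.*

**Theorem 3.** *The equality $g(d)=\binom{d+2}2$ holds if and only if $d\in\{1,8\}$.*

A set is *isosceles* if every three of its points determine at most two distances. The problem of finding the largest size $\operatorname{iso}(d)$ of such a set in $\mathbb R^d$ goes back to Erdős in 1946. The answer was known for $d\le22$; see [14].

**Corollary 4.** *For all but $O(D^{9/10})$ integers $d\le D$, we have $\operatorname{iso}(d)=\binom{d+1}2+1$.*

We do not determine $g(d)$ in the exceptional dimensions. Removing the exception in Theorem 2 would rule out tight spherical $4$-designs in all large dimensions, which is a long-standing open problem [3].

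Besides (1.1) and the values of $g(d)$ for $d\le8$, the three theorems use the following results.

* **(A)** (Larman–Rogers–Seidel [10].) If a two-distance set in $\mathbb R^d$ has more than $2d+3$ points, its squared distances have ratio $(\ell-1):\ell$ for an integer $\ell\ge2$.
* **(B)** ([5, Theorem 1.1].) If $\ell=2$ and $d\ge10$, the set has at most $\binom{d+1}2$ points, with equality only for sets similar to $\mathcal J_d$.
* **(C)** (Jiang–Tidor–Yao–Zhang–Zhao; a weakening of the general upper bound in [9].) Fix $-1\le\beta<0\le\alpha<1$. A set of unit vectors in $\mathbb R^d$ with pairwise inner products in $\{\alpha,\beta\}$ has at most $(p+o(1))d$ elements, where $p=\max\{2,\lfloor-\alpha/\beta\rfloor+1\}$.

**Method.** If a two-distance set has at least $\binom{d+1}2$ points, its fourth moments are nearly determined by its lower moments. In the equality case of (1.1) this gives exact commutation relations, which we solve. In general, it lets us attach to most points $x$ a projection $Q_x$, so that these projections nearly commute. The traces $\operatorname{tr}(Q_xQ_y)$ are then close to integers. This is a new arithmetic restriction on the two distances, and for most $d$ it is compatible with (A) only when $\ell=2$.

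Lemma 2.1 is in the spirit of Petrov and Pohoata's proof [13] of the upper bound in (1.1). The compressed multiplication operators in Section 3 are familiar from cubature theory. Our use of the Jacobi identity there parallels the classical derivation of the Codazzi equations from the Gauss equations.

## 2. Moment identities

**Notation.** We write $\|\cdot\|$ for the Hilbert–Schmidt norm of a matrix, tensor or operator, and for the $L^2$ norm of a function. For such objects, $O(\cdot)$ refers to this norm. The operator norm is $\|\cdot\|_{\rm op}$. The symbols $\lesssim$ and $\asymp$ hide absolute constants, and $f\otimes g$ is the operator $u\mapsto\langle u,g\rangle f$.

Let $\mathcal S$ be the space of symmetric $d\times d$ matrices, with the trace inner product and identity operator $\mathrm{Id}$. Write $A(u,v)=u^TAv$. A symmetric $3$-tensor $T$ is also viewed as a map $u\mapsto T_u$ from $\mathbb R^d$ to $\mathcal S$, and $T_i=T_{e_i}$. Note that $\sum_iT_i^2=T^*T$.

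In Sections 2–6, $X$ is a two-distance set that affinely spans $\mathbb R^d$, and $n=|X|\ge\binom{d+1}2$. The symbols $\mathbb E$ and $L^2$ refer to the uniform probability measure on $X$. Normalize so that $\mathbb Ex=0$ and $\mathbb E|x|^2=d$. Write the squared distances as $2(a-1)\gamma$ and $2(a+1)\gamma$, with $\gamma>0$. When (A) applies, $a=2\ell-1$. Put
$$w=d-a\gamma,\qquad c=\frac{(a^2-1)\gamma^2}n,\qquad h=c+2w,\qquad \xi(x)=\frac{|x|^2-d}2,$$
$$M=\mathbb E\,xx^T=I+\eta,\quad T=\mathbb E\,x^{\otimes3},\quad V=\mathbb E\,\xi^2,\quad b=\mathbb E\,\xi x,\quad r=\mathbb E\,\xi xx^T.$$
Then $\operatorname{tr}\eta=0$, $\operatorname{tr}r=2V$ and $\operatorname{tr}T_i=2b_i$. Choose coordinates in which $M$ is diagonal, with entries $m_i=1+\eta_i>0$.

The function
$$Z(x,y)=a\gamma-\tfrac12|x-y|^2=x\cdot y-w-\xi(x)-\xi(y)$$
equals $\pm\gamma$ for distinct $x,y\in X$, and equals $a\gamma$ for $x=y$. Therefore
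$$(x\cdot y)^2=\gamma^2+cn\delta_{xy}+2\big(w+\xi(x)+\xi(y)\big)\,x\cdot y-\big(w+\xi(x)+\xi(y)\big)^2. \tag{2.1}$$
This gives, for $x\in X$,
$$\gamma^2+c=d+\|\eta\|^2+w^2+2V, \tag{2.2}$$
$$\xi^2+(2w+2)\xi=\|\eta\|^2+V+2b\cdot x-\eta(x,x), \tag{2.3}$$
$$T^*(xx^T)=cx+2(w+\xi)(Mx-b)+2rx-\mathbb E[\xi^2x], \tag{2.4}$$
$$T^*T=cM+2wM^2+2(Mr+rM)-2bb^T, \tag{2.5}$$
$$\|r\|^2+2V^2+6w|b|^2=cV+8\eta(b,b)-4\langle\eta,T_b\rangle. \tag{2.6}$$
Indeed, (2.2) and (2.3) come from averaging (2.1) over both variables and over $y$. Multiplying (2.1) by $y$ and averaging over $y$ gives (2.4). Multiplying (2.4) by $x^T$ and averaging gives (2.5). Finally, averaging (2.1) against $\xi(x)\xi(y)$ gives
$$\|r\|^2=cV+2w|b|^2+4b\cdot\mathbb E[\xi^2x]-2V^2,$$
while (2.3) gives $\mathbb E[\xi^2x]=-2wb+2\eta b-T^*\eta$. These two equations yield (2.6).

Define $H:\mathcal S\to L^2$ by $(HA)(x)=A(x,x)$. Then $HH^*$ is the integral operator with kernel $(x\cdot y)^2$, and $H^*H$ is the fully symmetric tensor $\mathbb E\,x^{\otimes4}$. Let $P$ be the orthogonal projection of $L^2$ onto the complement of the affine functions. By (2.4),
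$$PHT_i=2P\big(\xi\,(m_ix_i-b_i)\big). \tag{2.7}$$

**Lemma 2.1.** *Define $\Pi$ by $H^*PH=c(\mathrm{Id}-\Pi)$. Then $0\preceq\Pi\preceq\mathrm{Id}$ and $\operatorname{tr}\Pi\le d+2$. If $n=\binom{d+2}2$, then $\Pi=(I\otimes I)/(d+2)$.*

*Proof.* By (2.1), $PHH^*P=cP-2P\xi\otimes P\xi$. Since $2P\xi=PHI$, this says that $PHG^2H^*P=cP$, where $G=(\mathrm{Id}+\frac12I\otimes I)^{1/2}$. Thus $G(\mathrm{Id}-\Pi)G$ is an orthogonal projection of rank $n-d-1$. Now $G^{-2}=\mathrm{Id}-(I\otimes I)/(d+2)$, so
$$0\preceq\mathrm{Id}-\Pi\preceq G^{-2},\qquad \operatorname{tr}(\mathrm{Id}-\Pi)\ge n-d-2.$$
If $n=\binom{d+2}2$, the projection is the identity. ∎

Projecting onto the constants, the linear functions and their complement gives
$$H^*H=M\otimes M+TM^{-1}T^*+c(\mathrm{Id}-\Pi). \tag{2.8}$$
View an operator $\Phi$ on $\mathcal S$ as a tensor $\Phi_{ij,kl}$, and define its contraction by $(\operatorname{Ric}\Phi)_{ik}=\sum_j\Phi_{ij,kj}$. This map preserves traces and positive semidefiniteness. It satisfies $\operatorname{Ric}(A\otimes A)=A^2$ and $\|\operatorname{Ric}\Phi\|\le\sqrt d\,\|\Phi\|$. Contracting (2.8) gives
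$$dM+2r=M^2+\sum_k\frac{T_k^2}{m_k}+\frac{c(d+1)}2I-c\operatorname{Ric}\Pi. \tag{2.9}$$
We write $s_i=\sum_{j,k}T_{ijk}^2/m_k$ for the diagonal entries of the sum in (2.9).

## 3. Proof of Theorem 3

The bound is attained for $d=1,8$, and $g(2)=5$. Suppose that $d\ge3$ and $n=\binom{d+2}2$. By (1.1), $X$ spans $\mathbb R^d$. Put $\rho=c/(d+2)$ and $\kappa=c/2+\rho$. Lemma 2.1 gives
$$\langle PHA,PHB\rangle=c\langle A,B\rangle-\rho\operatorname{tr}A\operatorname{tr}B. \tag{3.1}$$
We have $P\xi=\frac12PHI$, and (2.7) gives $P(\xi x_k)=PH(T_k+b_kI)/(2m_k)$. Hence
$$\langle P\xi,P(x_ix_j)\rangle=\rho\delta_{ij},\qquad \langle P(\xi x_k),P(x_ix_j)\rangle=\frac{cT_{ijk}}{2m_k}. \tag{3.2}$$

**Commutation relations.** On the space of affine functions, define self-adjoint operators by
$$\langle L_if,g\rangle=\mathbb E[x_ifg]\quad(1\le i\le d),\qquad \langle L_0f,g\rangle=\mathbb E[\xi fg]+\tfrac c2\nabla f\cdot\nabla g.$$
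Use the basis $\zeta_0=-1$, $\zeta_i=x_i/m_i$. We claim that
$$[L_i,L_j]=\kappa(\zeta_i\otimes\zeta_j-\zeta_j\otimes\zeta_i)\qquad(0\le i,j\le d). \tag{3.3}$$
Let $i,j,k\ge1$. By (3.1),
$$\langle[L_i,L_j]f,g\rangle=\langle P(x_if),P(x_jg)\rangle-\langle P(x_jf),P(x_ig)\rangle=\kappa(\partial_jf\,\partial_ig-\partial_if\,\partial_jg),$$
and $\partial_if=\langle f,\zeta_i\rangle$. This proves (3.3) for nonzero indices.

The second formula in (3.2) shows that $\langle L_0x_k,L_ix_j\rangle=\mathbb E[\xi x_ix_jx_k]$. This is symmetric in $j,k$, so $\langle[L_i,L_0]x_k,x_j\rangle=0$. The first formula shows that $\langle[L_i,L_0]x_j,1\rangle=\kappa\delta_{ij}$. Since commutators of self-adjoint operators are skew-adjoint, (3.3) follows.

Put $\varphi_{ij}=L_i\zeta_j-L_j\zeta_i$. For distinct $i,j,k\in\{0,\dots,d\}$, the Jacobi identity and (3.3) give
$$\varphi_{ij}\zeta_k+\varphi_{jk}\zeta_i+\varphi_{ki}\zeta_j=0$$
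as a symmetric tensor, that is, as a polynomial in formal variables $\zeta_0,\dots,\zeta_d$. Setting $\zeta_i=\zeta_j=0$ shows that $\varphi_{ij}=\alpha_{ij}\zeta_j-\alpha_{ji}\zeta_i$ for some scalars $\alpha_{ij}$. The coefficient of $\zeta_j\zeta_k$ then gives $\alpha_{ij}=\alpha_{ik}$. Thus there are scalars $\alpha_0,\dots,\alpha_d$ with
$$L_i\zeta_j-L_j\zeta_i=\alpha_i\zeta_j-\alpha_j\zeta_i. \tag{3.4}$$

**The matrix $M$ is the identity.** From now on $i,j,k\ge1$. Pair the $(0,i)$ case of (3.4) with $1$ and with $x_i$, and pair the $(i,k)$ case with $x_j$. This gives
$$\alpha_i=\frac{b_i}{m_i},\qquad r_{ii}=\alpha_0m_i-m_i^2-\frac c2,\qquad T_{ijk}\Big(\frac1{m_k}-\frac1{m_i}\Big)=\alpha_i\delta_{jk}-\alpha_k\delta_{ij}. \tag{3.5}$$
The first formula in (3.2) now implies $\sum_k\alpha_kT_{iik}=r_{ii}-\rho$. Multiply the last equation of (3.5) by $T_{ijk}$, sum over $j,k$, and use (2.5). We obtain
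$$s_i=\frac{\|T_i\|^2+2b_i^2}{m_i}-r_{ii}+\rho=c+2wm_i+3r_{ii}+\rho.$$
Substituting into (2.9) gives
$$r_{ii}=(d-2w)m_i-m_i^2-c(d+3)/2. \tag{3.6}$$
Comparison with (3.5) yields $(d-2w-\alpha_0)m_i=c(d+2)/2\ne0$. So all $m_i$ are equal, and $M=I$. The last equation of (3.5) then forces $b=0$. Hence $r=\rho I$ by (3.2), and $V=d\rho/2$.

**The parameters.** Equation (3.6) becomes
$$4w+(d^2+5d+8)\rho=2(d-1).$$
By (2.3), $\|P(\xi x_i)\|^2=V-(2w+2)\rho-\rho^2$. By (3.1) and (2.5), the same quantity equals $\frac c4\|T_i\|^2=\frac c4(c+2w+4\rho)$. Equating these gives
$$2(d+6)w+(d+4)^2\rho=2(d-4).$$
With $q=d^2+7d+8$, the solution is $\rho=2(d+1)/q$ and $w=-(6d+8)/q$. Consequently
$$a\gamma=d-w=\frac{(d+1)(d+2)(d+4)}q,\qquad (a^2-1)\gamma^2=cn=\frac{(d+1)^2(d+2)^2}q,$$
and therefore
$$a^2=\frac{(d+4)^2}{d+8}=d+\frac{16}{d+8}.$$
By (A), $a$ is an integer. Thus $d=8$. ∎

## 4. Large sets are nearly isotropic

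In Sections 4–6 we assume that $a\ge a_0$ and $d\ge d_0$, where $a_0,d_0$ are sufficiently large absolute constants. Implied constants do not depend on them. Put $\varepsilon=\gamma/d$.

Since $d=\frac12\mathbb E|x-y|^2\ge(1-\frac1n)(a-1)\gamma$, we have $a\gamma\lesssim d$. So $c\lesssim1$, and $\varepsilon\lesssim1/a_0$ is as small as we wish. By (2.2), $\gamma\gtrsim\sqrt d$ and $m_i\lesssim\gamma$. Averaging $Z(x,y)$ over $y$ gives $|w+\xi(x)|\lesssim\gamma$. As $\mathbb E\xi=0$, it follows that
$$|w|,\,|\xi(x)|\lesssim\gamma,\qquad |x|^2\lesssim d,\qquad |r(u,v)|\lesssim\gamma\sqrt{M(u,u)M(v,v)}.$$
Since $n=d^2/2+O(d)$, we also have
$$c=\big((d-w)^2-\gamma^2\big)/n=2+O(\varepsilon). \tag{4.1}$$

**Lemma 4.1.** *Every $m_i$ is at most $2$.*

*Proof.* Let $L=\{i:m_i>2\}$, and let $N$ be its complement. By (2.5),
$$\|T_k\|^2\lesssim m_k+\gamma m_k^2,\qquad \|T_u\|^2\lesssim\gamma|u|^2\ \text{ for $u$ supported on }N. \tag{4.2}$$
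The numbers $\pi_i=(\operatorname{Ric}\Pi)_{ii}$ are nonnegative and have sum at most $d+2$. The diagonal of (2.9) reads
$$(1+O(\varepsilon))\,dm_i=s_i+(1+O(\varepsilon))\,d-c\pi_i. \tag{4.3}$$
Hence $\max(1-m_i,0)\lesssim\varepsilon+\pi_i/d$. Since $\operatorname{tr}\eta=0$, this gives $\sum_i|\eta_i|\lesssim\varepsilon d$. It also shows that only $O(1)$ indices have $m_k<\frac12$. So, by (4.2),
$$\sum_{m_k<1/2}\|T_k\|^2/m_k\lesssim\gamma. \tag{4.4}$$
Thus $s_i\le2\|T_i\|^2+O(\gamma)\lesssim\gamma(1+m_i^2)$. By (4.3), every $i\in L$ therefore satisfies $m_i\gtrsim1/\varepsilon$.

Suppose that $L\neq\emptyset$, and put $W=\sum_{i\in L}m_i$. Then $2<W\lesssim\varepsilon d$ and $|L|\lesssim\varepsilon W$. Summing (4.3) over $L$ gives
$$\sum_{i\in L}\sum_{j,k}T_{ijk}^2/m_k\ge dW/2.$$
The terms with $k\in L$ or $m_k<\frac12$ contribute $O(\gamma W)$. Let $A_i$ be the $N\times N$ block of $T_i$. It follows that
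$$dW\lesssim\sum_{i,j\in L,\ k\in N}T_{ijk}^2+\sum_{i\in L}\|A_i\|^2. \tag{4.5}$$
Write $x=x_L+x_N$ according to the coordinates. By (4.2), the first sum is
$$\mathbb E\,T_{x_N}(x_L,x_L)\lesssim W\sqrt{\gamma d}=\sqrt\varepsilon\,dW.$$

To bound the second sum, let $A\in\mathcal S$ be traceless and supported on $N\times N$. Full symmetry of $H^*H$ gives $\mathbb E\,A(x,x)^2=\sum(H^*H)_{ik,jl}A_{ij}A_{kl}$. Inserting (2.8), we get
$$\mathbb E\,A(x,x)^2\le\sum_k\frac{\|T_kA\|^2}{m_k}+O(1+\|\Pi\|)\|A\|^2\lesssim\gamma\|A\|^2.$$
The last step uses $\sum_kT_k^2=T^*T$, (4.2), (4.4) and $\|\Pi\|^2\le d+2$.

Apply this to the traceless part $A_i^\circ$ of the $N\times N$ matrix $A_i$. Since $\|A_i^\circ\|^2=\mathbb E[x_iA_i^\circ(x,x)]$, Cauchy–Schwarz gives $\|A_i^\circ\|^2\lesssim\gamma m_i$. Also $\operatorname{tr}A_i=\mathbb E[x_i(2\xi-|x_L|^2)]$, so
$$(\operatorname{tr}A_i)^2\lesssim m_i(\gamma^2+dW)\lesssim\varepsilon d^2m_i.$$
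As $|N|\ge d/2$, we get $\|A_i\|^2\lesssim\varepsilon dm_i$. The right side of (4.5) is therefore $O(\sqrt\varepsilon\,dW)$, a contradiction. ∎

In particular $\|\eta\|_{\rm op}\le1$ and $|b|^2\le2V$. By (2.5),
$$\|T^*T-hI\|\lesssim(1+|w|)\|\eta\|+\|r\|+V. \tag{4.6}$$

**Lemma 4.2.** *The quantities $\|\eta\|$, $\|r\|$, $V$, $|w||b|^2$ and $\max(-w,0)$ are $O(1)$. Moreover,*
$$d\|\eta\|^2\lesssim\|\eta\|+|\langle\operatorname{Ric}\Pi,\eta\rangle|, \tag{4.7}$$
$$\gamma^2=d+w^2+O(1),\qquad |d-a^2|\lesssim1+w^2. \tag{4.8}$$

*Proof.* Put $Y=(\|r\|^2+V^2+|w||b|^2)^{1/2}$. The trace of (2.5) is nonnegative and $\|M\|^2\ge d$, so
$$\max(-w,0)\lesssim1+\|r\|/\sqrt d.$$
Equation (2.5) also gives $\|T_b\|^2\lesssim Y+Y^2$. Hence (2.6) yields
$$Y^2\lesssim Y+Y^2/\sqrt d+\|\eta\|(1+Y),$$
and so $Y\lesssim1+\|\eta\|$.

Put $t_{ik}=\sum_jT_{ijk}^2$. Pair (2.9) with $\eta$, and use $1/m_k=1-\eta_k/m_k$ and $\operatorname{tr}\eta=0$. This gives
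$$d\|\eta\|^2=\big\langle(M^2-I)+(T^*T-hI)-2r-c\operatorname{Ric}\Pi,\ \eta\big\rangle-\sum_{i,k}\frac{t_{ik}\eta_i\eta_k}{m_k}.$$
The matrix $(t_{ik})$ is symmetric and nonnegative, with row sums $O(\gamma)$. So the terms with $m_k\ge\frac12$ contribute $O(\gamma\|\eta\|^2)$ to the last sum. The remaining terms have $|\eta_i|\le1\le2|\eta_k|$, and they obey the same bound by (4.4). Using (4.6) and absorbing $O(\gamma\|\eta\|^2)$ into the left side gives (4.7).

Since $|\langle\operatorname{Ric}\Pi,\eta\rangle|\le d+2$, we get $\|\eta\|\lesssim1$, and then $Y\lesssim1$. Finally, (4.8) follows from (2.2) and $a=(d-w)/\gamma$. ∎

## 5. At most two extra points

Assume now also that $w\ge w_0$, a sufficiently large absolute constant. Then $h\asymp w\lesssim\varepsilon d$ and $|b|\lesssim h^{-1/2}$.

**Lemma 5.1.** *We have $\|\eta\|\lesssim h^{-1/2}$.*

*Proof.* Put $B=TT^*/h$. By (2.7),
$$\operatorname{tr}\big((\mathrm{Id}-\Pi)B\big)=\frac1{ch}\sum_i\|PHT_i\|^2\lesssim \frac dh.$$
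By (4.6), $T^*T/h=I+O(1)$. Therefore $\|B\|^2=\|T^*T/h\|^2=2\operatorname{tr}B-d+O(1)$, and
$$\|\Pi-B\|^2\le d+2-2\operatorname{tr}(\Pi B)+\|B\|^2\lesssim d/h.$$
Since $\operatorname{Ric}B=T^*T/h$, we obtain $\operatorname{Ric}\Pi=I+O(d/\sqrt h)$. Now apply (4.7). ∎

Let $H_0A=HA-\mathbb E[HA]$, so that $H_0^*H_0=H^*H-M\otimes M$. Lemma 5.1 gives $\|M^{-1}\|_{\rm op}\lesssim1$. Hence, by (4.6) and (2.8),
$$\|T\|_{\rm op},\ \|H_0\|_{\rm op}\lesssim\sqrt h. \tag{5.1}$$
By (2.3), the function $\xi^2+2w\xi-V=-2\xi+2b\cdot x-H_0\eta$ has mean zero and norm $O(1)$. Pairing it with $x$ and with $xx^T$ gives
$$\mathbb E[\xi^2x]=-2wb+O(1),\qquad \mathbb E[\xi^2xx^T]=-2wr+VM+O(\sqrt h). \tag{5.2}$$

Put $\chi=1+\xi/w$ and $\beta=b/w$. Define $U,U':\mathbb R^d\to L^2$ by
$$(Uu)(x)=(\chi x-\beta)\cdot u,\qquad (U'u)(x)=(\xi x-b)\cdot u.$$
Since $w+\xi(x)+\xi(y)=w\chi(x)\chi(y)-\xi(x)\xi(y)/w$, centering (2.1) in both variables gives
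$$H_0H_0^*=c-c\,(1\otimes1)+2wUU^*-\tfrac2wU'U'^*-2\,\xi\otimes\xi. \tag{5.3}$$

**Proposition 5.2.** *Under the present assumptions, $n\le\binom{d+1}2+2$.*

*Proof.* The mean-zero functions $f$ with $H_0^*f\in\mathbb RI$ form a space of dimension at least $n-\binom{d+1}2$. They satisfy $\|H_0^*f\|^2=4\langle f,\xi\rangle^2/d$. Put $\hat x=(\sqrt{2+4/d},\sqrt{2/w}\,x)\in\mathbb R^{d+1}$. For these $f$, (5.3) gives
$$c\|f\|^2\le\big|\mathbb E[f\xi\hat x]\big|^2.$$
So $\mathbb E[\xi^2\hat x\hat x^T]$ has at least $n-\binom{d+1}2$ eigenvalues that are at least $c$. By (5.2), this matrix is within $O(h^{-1/2})$ in operator norm of
$$\mathcal N=\begin{pmatrix}2V&-4\sqrt w\,b^T\\-4\sqrt w\,b&-4r\end{pmatrix}.$$
The last two terms of (2.6) are $O(h^{-1/2})$. Therefore
$$\|\mathcal N\|^2=4V^2+32w|b|^2+16\|r\|^2\le16cV-28V^2+O(h^{-1/2})\le\tfrac{16}7c^2+O(h^{-1/2}).$$
Since $16/7<3$ and $c\asymp1$, there are at most two such eigenvalues when $w_0$ is large. ∎

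## 6. An integrality condition

In this section assume further that $h\ge d^{1/5}$. Put
$$\nu=(h+d/h^2)^{1/2},\qquad \tau=\nu^2/h^3\lesssim1,\qquad \sigma=h/d.$$

**Lemma 6.1.** *There is a symmetric $3$-tensor $K$ such that:*

1. *$\|K\|_{\rm op}\lesssim\sqrt h$, $K^*K=hI+O(\nu)$ and $|K^*I|\lesssim1$;*
2. *$\mathbb E\,|K^*(xx^T)-h\chi x|^2\lesssim\nu^2$;*
3. *$\Phi=KK^*+\sigma I\otimes I$ is within $O(\nu)$ of a fully symmetric $4$-tensor.*

*Proof.* By (5.2), $U^*U=(1+V/w^2)M+O(h^{-3/2})$ and $\|U'^*U'\|\lesssim h+\sqrt d$. Hence $\|U\|_{\rm op}\lesssim1$ and, by (5.3),
$$U^*U=I+O(\nu/h),\qquad H_0H_0^*=c+2wUU^*+O(\nu). \tag{6.1}$$
Put $K_0=H_0^*U$. Then $\|K_0\|_{\rm op}\lesssim\sqrt h$, and
$$H_0K_0=hU+O(\nu),\qquad K_0^*K_0=hI+O(\nu). \tag{6.2}$$
Define
$$K_{ijk}=\mathbb E[\chi x_ix_jx_k]-\beta_i\delta_{jk}-\beta_j\delta_{ik}-\beta_k\delta_{ij}.$$
Then $(K-K_0)u=(\beta\cdot u)\eta-\beta u^T-u\beta^T$, and $|\beta|\lesssim h^{-3/2}$. So $\|K-K_0\|_{\rm op}\lesssim1$ and $\|K-K_0\|\lesssim\nu/\sqrt h$. It follows that replacing $K_0$ by $K$ changes $K_0^*K_0$ and $K_0K_0^*$ by $O(\nu)$. Also $K^*I=2U^*\xi-2\beta=O(1)$. This proves (1).

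The first formula in (6.2) says that $K_0^*(xx^T-M)-h(\chi x-\beta)$ has $L^2$ norm $O(\nu)$. The vectors $h\beta$ and $K_0^*M=U^*(2\xi+H_0\eta)$ are $O(1)$. The function
$$(K-K_0)^*(xx^T)=\eta(x,x)\beta-2(\beta\cdot x)x$$
has $L^2$ norm $O(\sqrt d\,|\beta|)=O(\nu)$. This proves (2).

By (6.1) and the Hoffman–Wielandt inequality, the eigenvalues $\lambda$ of $H_0H_0^*$ satisfy
$$\sum_\lambda\operatorname{dist}(\lambda,\{c,h\})^2\lesssim\nu^2.$$
Because $n\ge\dim\mathcal S$, the eigenvalues of $\Sigma=H_0^*H_0$, including its zero eigenvalues, form a sub-multiset of these. They are all $O(h)$, so $(\Sigma-c)(\Sigma-h)=O(h\nu)$. On the other hand, (6.1) gives
$$(\Sigma-c)\Sigma=H_0^*(H_0H_0^*-c)H_0=2wKK^*+O(h\nu).$$
Subtracting and dividing by $h$, we obtain
$$H^*H=M\otimes M+c\,\mathrm{Id}+\tfrac{2w}hKK^*+O(\nu). \tag{6.3}$$
Applying $\operatorname{Ric}$ and using (1) shows that $d\eta$ is within $O(\sqrt d\,\nu)$ of a scalar matrix. Since $\eta$ is traceless, $\|\eta\|\lesssim\nu/\sqrt d$. Thus $M\otimes M=I\otimes I+O(\nu)$.

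The tensors $H^*H$ and $\mathrm{Id}+\frac12I\otimes I$ are fully symmetric. So, by (6.3), the tensor $(1-\frac c2)I\otimes I+\frac{2w}hKK^*$ is within $O(\nu)$ of a fully symmetric one. Finally, (4.1) and (4.8) give $1-c/2=2w/d+O(1/d)$, and $\|I\otimes I\|=d$. This proves (3). ∎

For $u\in\mathbb R^d$, define the symmetric $(d+1)\times(d+1)$ matrix
$$S_u=\begin{pmatrix}0&\sqrt\sigma\,u^T\\ \sqrt\sigma\,u&K_u\end{pmatrix}.$$
Then $\|S_u\|\lesssim\sqrt h\,|u|$, and
$$\operatorname{tr}(S_uS_v)=(K^*K+2\sigma I)(u,v),\qquad K^*K+2\sigma I=hI+O(\nu). \tag{6.4}$$
Call $x\in X$ *good* if $\xi(x)\ge-w$. The proportion of points that are not good is at most $V/w^2\lesssim h^{-2}$. For good $x$ we have $|\xi|\le|\xi^2+2w\xi|/w$, so
$$\mathbb E[1_{\rm good}\,\xi^2]\lesssim h^{-2}. \tag{6.5}$$

**Lemma 6.2.** *For independent uniform $x,y\in X$,*
$$\mathbb E\|[S_x,S_y]\|^2\lesssim\nu^2,\qquad \mathbb E\big[1_{\rm good}\|S_x^2-hS_x-hI\|^2\big]\lesssim h\nu^2.$$

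*Proof.* Block multiplication gives
$$S_uS_v=S_{K_uv}+\sigma(u\cdot v)I+R(uv^T).$$
Here $R$ is linear, and $R(e_je_k^T)$ is supported on the lower right block, with $(i,l)$ entry $\Phi_{ij,kl}-\Phi_{il,jk}$. By Lemma 6.1(3), $\|R\|\lesssim\nu$. Since $[S_x,S_y]=R(xy^T-yx^T)$ and $M\preceq2I$, the first estimate follows.

The nonzero block of $R(I)$ is $K^*K+\sigma I-K_{K^*I}-hI$, which is $O(\nu)$. Thus $R(M)=R(I)+R(\eta)=O(\nu)$. Applying (5.1) to each entry of $R(xx^T-M)$ then gives $\mathbb E\|R(xx^T)\|^2\lesssim h\nu^2$. Finally,
$$S_x^2-hS_x-hI=S_z+2\sigma\xi I+R(xx^T),\qquad z=K^*(xx^T)-hx.$$
By Lemma 6.1(2) and (6.5), $\mathbb E[1_{\rm good}|z|^2]\lesssim\nu^2+d/h^2\lesssim\nu^2$. The middle term contributes $O(1/d)$ by (6.5). This proves the second estimate. ∎

**Proposition 6.3.** *Put $\Delta=\gamma/(w+3)$. Then*
$$\operatorname{dist}(2\Delta,\mathbb Z)\lesssim\frac{\gamma^2\nu^2}{d\,h^3}+\frac{\gamma\nu}{\sqrt d\,h^2}. \tag{6.6}$$

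*Proof.* Let $\mu=\sqrt{h^2+4h}$ and $A_x=\big(S_x+\frac{\mu-h}2I\big)/\mu$. Then
$$A_x^2-A_x=(S_x^2-hS_x-hI)/\mu^2.$$
For good $x$, let $Q_x$ be the spectral projection of $A_x$ for $[\frac12,\infty)$. For other $x$, put $Q_x=A_x$. Write $E_x=A_x-Q_x$. Since $\operatorname{dist}(\lambda,\{0,1\})\le2|\lambda^2-\lambda|$ for real $\lambda$, Lemma 6.2 gives $\mathbb E\|E_x\|^2\lesssim\tau$.

Any two orthogonal projections $Q,Q'$ satisfy
$$\operatorname{dist}(\operatorname{tr}QQ',\mathbb Z)\le\|[Q,Q']\|^2.$$
Indeed, if $\lambda\in[0,1]$ runs over the eigenvalues of $QQ'Q$, the trace is $\sum\lambda$ and the right side is $2\sum\lambda(1-\lambda)$. For good $x,y$ we have
$$\|[Q_x,Q_y]\|\le\|[A_x,A_y]\|+2\|E_x\|+2\|E_y\|+2\|E_x\|\|E_y\|.$$
Pairs that are not both good have probability $O(h^{-2})$. Therefore
$$\mathbb E\operatorname{dist}(\operatorname{tr}Q_xQ_y,\mathbb Z)\lesssim h^{-2}+\nu^2/h^4+\tau+\tau^2\lesssim\tau. \tag{6.7}$$

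Choose $x,x',y,y'\in X$ independently. Put $u=x-x'$, $v=y-y'$, $E=E_x-E_{x'}$ and $E'=E_y-E_{y'}$. Then
$$\operatorname{tr}\big((Q_x-Q_{x'})(Q_y-Q_{y'})\big)=\operatorname{tr}\Big(\Big(\frac{S_u}\mu-E\Big)\Big(\frac{S_v}\mu-E'\Big)\Big)=\frac{u\cdot v}{h+4}+F+\operatorname{tr}(EE'), \tag{6.8}$$
where
$$F=\frac{\operatorname{tr}(S_uS_v)-h\,u\cdot v}{\mu^2}-\frac{\operatorname{tr}(S_uE')+\operatorname{tr}(ES_v)}\mu.$$
The first term of $F$ has $L^2$ norm $O(\nu/h^2)$ by (6.4). For fixed $E'$, the linear functional $u\mapsto\operatorname{tr}(S_uE')$ has norm $O(\sqrt h\|E'\|)$. The vector $u$ is independent of $E'$, with mean zero and covariance $2M$. The same reasoning applies to $\operatorname{tr}(ES_v)$, so $\|F\|\lesssim\nu/h^2$. Also $\mathbb E|\operatorname{tr}(EE')|\lesssim\tau$.

If $\{x,x'\}$ and $\{y,y'\}$ are disjoint, then
$$u\cdot v=Z(x,y)-Z(x,y')-Z(x',y)+Z(x',y')\in\{0,\pm2\gamma,\pm4\gamma\}.$$
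The remaining quadruples contribute $O(d^2/n)=O(1)$ to $\mathbb E(u\cdot v)^2=4\|M\|^2\ge4d$. Hence the event $u\cdot v\in\{\pm2\gamma,\pm4\gamma\}$ has probability $p\gtrsim d/\gamma^2$.

Put $\delta=\operatorname{dist}(4\gamma/(h+4),\mathbb Z)$. On this event, $u\cdot v/(h+4)$ is at distance at least $\delta/2$ from $\mathbb Z$. So (6.7), (6.8) and Cauchy–Schwarz give
$$p\delta\lesssim\tau+\sqrt p\,\nu/h^2.$$
This bounds $\delta$ by the right side of (6.6).

Finally, $c=2-4w/d+O(1/d)$ gives $h+4=2(w+3)(1+O(1/d))$. Thus $4\gamma/(h+4)$ differs from $2\Delta$ by $O(\gamma/(hd))$. This is absorbed in (6.6), since $\nu\gtrsim h/\sqrt d$. ∎

## 7. Bounded distance ratios

**Proposition 7.1.** *Fix $\ell\ge3$. A two-distance set $X\subset\mathbb R^d$ with squared distances $2\ell-2$ and $2\ell$ has $n\le(1/\ell+o(1))d^2$ points.*

*Proof.* Join two points when they are at the shorter distance. Fix a large integer $s$, and put $t=s^2$. In this proof, implied constants may depend on $\ell$ and $s$.

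Relative to the centroid of an $\ell$-clique, its common neighbours have squared norm $\ell-1/\ell$ and inner products $1-1/\ell$ and $-1/\ell$. By (C), there are $O(d)$ of them. Thus there are $O(n^\ell d)$ cliques of size $\ell+1$. If there is no independent set of size $t$, Ramsey's theorem and averaging give $\Omega(n^{\ell+1})$ such cliques for large $n$, and so $n=O(d)$. We may therefore assume that there is an independent set $B$ of size $t$.

Take the centroid of $B$ as origin. If $x\in X\setminus B$ has $j$ neighbours in $B$, then
$$|x|^2=\ell+\frac{\ell-2j}t,\qquad x\cdot y=1_{x\sim y}-\frac jt\quad(y\in B).$$
The Gram matrix of $B$ has operator norm $\ell$. Therefore
$$j(t-j)/t=\sum_{y\in B}(x\cdot y)^2\le\ell(\ell+1),$$
and so $\min(j,t-j)\le C_\ell:=2\ell(\ell+1)$. For large $t$, the points with $t-j\le C_\ell$ have squared norm at most $\ell-\frac32$. Their mutual inner products are then at most $-\frac12$, so there are $O(1)$ of them.

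Split $B$ into $s$ blocks of size $s$. For some block, the set $X_0$ of points outside $B$ with no neighbour in that block has size
$$n_0\ge(1-C_\ell/s)n-O(1).$$
Relative to the centroid of that block, $X_0$ has Gram matrix $A+\ell I+(\ell/s)J$. Here $A$ is its adjacency matrix and $J$ is the all-ones matrix.

Project the neighbours in $X_0$ of a point $x\in X_0$ onto $x^\perp$. The resulting vectors have equal norms, and their inner products are $1+\theta$ and $\theta$, where
$$\theta=\frac\ell s-\frac{(1+\ell/s)^2}{\ell+\ell/s}\longrightarrow-\frac1\ell\qquad(s\to\infty).$$
For large $s$ we have $-1<\theta<0$ and $\lfloor-1/\theta\rfloor\le\ell$. By (C), every degree in $X_0$ is at most $(\ell+o(1))d$.

The matrix $A+\ell I$ has rank at most $d+1$. Cauchy–Schwarz applied to its eigenvalues gives
$$(\ell n_0)^2\le(d+1)\,n_0\big(\ell^2+(\ell+o(1))d\big).$$
Hence $n_0\le(1/\ell+o(1))d^2$. Let $d\to\infty$, and then $s\to\infty$. ∎

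## 8. Proofs of Theorems 1 and 2 and Corollary 4

Let $d$ be large. Let $X\subset\mathbb R^d$ be a two-distance set with $n\ge\binom{d+1}2$ points that is not similar to $\mathcal J_d$. By (1.1) and Theorem 3, $X$ affinely spans $\mathbb R^d$. By (A), $a=2\ell-1$ is an odd integer. By (B) and Proposition 7.1, $a\ge a_0$. So Section 4 applies.

**Proof of Theorem 2.** If $n>\binom{d+1}2+2$, Proposition 5.2 gives $w<w_0$. Lemma 4.2 then gives $|d-a^2|=O(1)$. The finitely many small dimensions are covered by enlarging $C$. ∎

**Proof of Theorem 1.** We show that $a\asymp\sqrt d$, and that each $a$ is compatible with only $O(a^{4/5})$ values of $d$. Summing over $a\lesssim\sqrt D$ then gives $O(D^{9/10})$ exceptional dimensions.

If $h<d^{1/5}$, Lemma 4.2 gives $|d-a^2|\lesssim d^{2/5}$, which suffices. So assume that $h\ge d^{1/5}$. Then Proposition 6.3 applies.

*The case $\Delta\le5/4$ is impossible.* In this case $\gamma\asymp h\gtrsim\sqrt d$, so $\nu^2\asymp h$. By (4.8),
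$$\gamma-w=\frac{d+O(1)}{\gamma+w}\asymp\frac1\varepsilon,$$
which is large. Hence $\Delta>1$ and $\operatorname{dist}(2\Delta,\mathbb Z)=2(\Delta-1)\asymp d/h^2$. But (6.6) bounds this by $O((hd)^{-1/2})$. This forces $h\gtrsim d$, which contradicts $h\lesssim\varepsilon d$ when $a_0$ is large.

*The case $\Delta>5/4$.* Here (4.8) gives $\gamma\asymp\sqrt d$, and so $a\asymp\sqrt d$. Put $\lambda=1/\Delta<4/5$, so that $w=\lambda\gamma-3$. Substituting $d=a\gamma+w$ into (4.8) gives
$$(1-\lambda^2)\gamma=a-5\lambda+O(1/a).$$
Since $d=(a+\lambda)\gamma-3$, we obtain
$$d=f_a(\lambda)+O(1),\qquad f_a(\lambda)=\frac{(a+\lambda)(a-5\lambda)}{1-\lambda^2}.$$
Let $j\ge3$ be an integer nearest to $2\Delta$. Then $j\asymp a/h\lesssim a^{3/5}$, and (6.6) gives
$$|2\Delta-j|\lesssim h^{-3/2}+\frac a{h^3}+\frac{a^2}{h^5}\asymp\frac{j^{3/2}}{a^{3/2}}+\frac{j^3}{a^2}+\frac{j^5}{a^3}.$$
We have $|\lambda-2/j|\lesssim|2\Delta-j|/j^2$, and $|f_a'|\lesssim a^2/j$ between $\lambda$ and $2/j$. Therefore
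$$|d-f_a(2/j)|\lesssim1+\frac{a^{1/2}}{j^{3/2}}+\frac{j^2}a.$$
For fixed $a$, summing over $j\lesssim a^{3/5}$ leaves
$$O(a^{3/5}+a^{1/2}+a^{4/5})=O(a^{4/5})$$
possible integers $d$. ∎

**Proof of Corollary 4.** The set $\mathcal J_d$ together with its centre is isosceles, which gives the lower bound. Yi [14] proved that, for $d\ge2$,
$$\operatorname{iso}(d)=\max\{g(d),\ g_{\rm sph}(d)+1,\ g_{\rm sph}(d-1)+3\},$$
where $g_{\rm sph}(d)\le g(d)$ is the largest size of a two-distance set on a sphere in $\mathbb R^d$. Apply Theorem 1 to $d$ and $d-1$. ∎
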